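\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}

\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}\def\P{{\mathbb P}}\def\D{{\mathbb D}}
\def\cA{{\mathcal A}}\def\cB{{\mathcal B}}\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}\def\cF{{\mathcal F}}\def\cG{{\mathcal G}}
\def\cJ{{\mathcal J}}\def\cK{{\mathcal K}}\def\cM{{\mathcal M}}
\def\cO{{\mathcal O}}\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}\def\cX{{\mathcal X}}\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\sHom{{\mathcal H}om}\def\sEnd{{\mathcal E}nd}\def\sExt{{\mathcal E}xt}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Def}{Def}
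\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\td}{td}

\title{The Weak Splitting Property of Hyperk\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Beauville's weak splitting conjecture for every projective
hyperk\"ahler manifold with $b_2\ge 5$: a polynomial in divisor classes which
vanishes in cohomology vanishes in the rational Chow ring. Nothing is assumed
about the deformation type or the Picard number. We first construct, in every
such deformation class, a derived equivalence whose kernel is a vector bundle.
It comes from two moduli spaces of modules over a quantization of a manifold with
two Lagrangian fibrations. Then we use the rigidity of such kernels to control
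their Chern classes in the Chow ring, and deduce the conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

Varieties are complex unless another base is named. Chow rings have rational
coefficients.

\begin{defn}
A {\em hyperk\"ahler manifold} is a simply connected compact K\"ahler manifold
$X$, of dimension $2n$, such that $H^0(X,\Omega^2_X)$ is spanned by a symplectic
form $\sigma$. We write $q$ for its Beauville--Bogomolov form. A projective $X$
has the {\em weak splitting property} if the subring of $\CH(X)$ generated by
divisors injects into $H^*(X,\Q)$.
\end{defn}

Beauville conjectured in [Bea2] that this property always holds. Our main
result is the following.

\begin{thm}\label{main}
Every projective hyperk\"ahler manifold with $b_2\ge5$ has the weak splitting
property.
\end{thm}

All known hyperk\"ahler manifolds have $b_2\ge7$, and the property is trivial in
Picard number one. So the only case of the conjecture which we do not treat is
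that of a hypothetical manifold with $b_2=4$ and Picard number two.

\begin{defn}
Let $X,Y$ be deformation equivalent projective hyperk\"ahler manifolds. A
{\em Fourier bundle} is a possibly twisted vector bundle on $X\times Y$ which is
the kernel of an equivalence between the (twisted) derived categories of $X$ and
$Y$.
\end{defn}

Most of the work goes into the next theorem.

\begin{thm}\label{fourier}
Every deformation class of hyperk\"ahler manifolds with $b_2\ge5$ contains
projective manifolds $X_1,X_2$ with an untwisted Fourier bundle on
$X_1\times X_2$.
\end{thm}

\begin{rem}
The weak splitting property is known for K3 surfaces [BV] and for several
explicit families, among them Fano varieties of lines [Voi2], generalized Kummer
varieties [Fu] and Hilbert schemes of K3 surfaces [MN]. Riess [Rie2] derived it
from the SYZ conjecture whenever $\NS(X)$ contains a nonzero isotropic class, for
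instance in Picard number at least $5$. The SYZ conjecture is now a theorem
[EM], [OAI]. To our knowledge the only entire deformation type of dimension $>2$
settled before is $\mathrm{Kum}^3$, by Floccari and Fu [FF].
\end{rem}

\begin{rem}
Fourier bundles were constructed and deformed by Markman [Mar2] for
$\mathrm{K3}^{[n]}$-type, and applied to Chow motives in [MSY]. The idea of
obtaining them from two transverse Lagrangian fibrations is due to Kapustka and
Kapustka [KK]. Hartlieb and Shah [HS] carried it out for $\mathrm{K3}^{[n]}$- and
OG10-type, using Poincar\'e sheaves on special fibrations with integral fibres. We
have no such sheaves. Instead we deform $X$ in a direction in which the curves in
the fibres cannot follow. Commutative deformations were used in this way in [Ran]
and [Wie, \S2]; ours is noncommutative. The last step of the proof of Theorem
\ref{main} is an analogue of the calculation of the Fourier transform of a line
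bundle on an abelian variety [Muk2], [Bea1].
\end{rem}

\section{Sheaves on Lagrangian Fibres}\label{sec-fibres}

\subsection{Basic Facts}

Fix a deformation class with $b_2\ge5$, and let $\Lambda$ be its lattice.

\begin{lem}\label{special}
The class contains a projective $X$ of Picard number two with Lagrangian
fibrations $\pi:X\to B$ and $\pi':X\to B'$, such that the pullbacks $e,f$ of very
ample bundles on $B,B'$ span both the nef and the pseudo-effective cone.
\end{lem}

\begin{proof}
By [AV1], [AV2] there is a constant $C$ such that the K\"ahler cone is the whole
positive cone whenever $\NS(X)$ contains no $v$ with $-C\le q(v)<0$. Fix
$h\in\Lambda$ with $q(h)>0$. Consider the primitive planes $N\subset\Lambda$ which
contain $h$ and an isotropic vector not orthogonal to $h$. By Meyer's theorem the
rational isotropic vectors are dense among the real ones. So the lines
$N\cap h^\perp$ are dense among the negative lines of $h^\perp$.

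The form $q|_N$ is a product of two integral linear forms. If $N$ contains a $v$
as above, these forms are bounded on $h$ and $v$. Then $q(h,v)$ is bounded, and
$N\cap h^\perp$ contains the nonzero vector $q(h)v-q(h,v)h$ of bounded square.
Such lines form a discrete set of negative lines. Hence some $N$ contains no such
$v$. By the surjectivity of the period map there is an $X$ with $\NS(X)=N$, and it
is projective [Huy1]. Its two isotropic rays are nef. They are semiample by [EM,
Thm.~1.1], [OAI], and define Lagrangian fibrations by [Mat]. Effective divisors
pair non-negatively with both rays, which gives the last assertion.
\end{proof}

We keep this $X$ until the end of Section \ref{sec-quant}. Every big line bundle
on it is ample. Put $\theta=e\otimes f$. Everything we say about $\pi$ holds also
for $\pi'$. The letter $p$ denotes projections from products.

The map $\pi$ is equidimensional. A smooth fibre $A$ is an abelian variety, and
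$H^2(X,\Q)\to H^2(A,\Q)$ has kernel $e^\perp$ [Mat], [Voi1]. Let
$B^\circ\subset B_{\rm reg}$ be the locus of smooth fibres. Then
$X^\circ=\pi^{-1}(B^\circ)$ is a torsor under an abelian scheme $J\to B^\circ$.
Let $V$ be the dual of the Fourier transform of a relatively ample line bundle on
$J^\vee$. By [Muk1], [Muk2], each $V_b$ is a simple semi-homogeneous bundle, hence
stable and projectively flat. Its translates are pairwise non-isomorphic, its
determinant is ample, and $R\Gamma(V_b)=\C$. By the global invariant cycle
theorem its {\em slope} $c_1(V_b)/\rk V_b$ is the restriction of $\mu f$, for a
rational $\mu>0$.

A point $x\in X^\circ$ over $b$ identifies $J_b$ with $X_b$. This turns $V_b$ into
a sheaf $F_x$ on $X$. Let $M$ be the connected component containing the $F_x$ of
the moduli space of $\theta$-semistable sheaves. Since $\chi(F_x)=1$, all sheaves
in $M$ are stable and there is a universal sheaf $\cF$ [HL, 4.6.5]. The support of
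any $F\in M$ is connected and has degree zero against $e\theta^{n-1}$, so it lies
in one fibre. Local functions on $B$ act on $F$ by scalars. We get a morphism
$\varpi:M\to B$ such that $\cF$ is a sheaf on $M\times_BX$.

Let $Y\subset M$ be the reduced closure of the image of the injective map
$X^\circ\to M$. It is birational to $X$. For $y\in Y$ we have the perfect complex
$$Q_y=Rp_*R\sHom(F_y,\cF|_{Y\times X})$$
on $Y$. We need two facts about $M$.

\begin{prop}\label{codim}
The map $X^\circ\to M$ extends to an open embedding $U\to M$, where $X\setminus U$
has codimension at least $2$. For $x\in U$ we have $Q_x\cong\cO_x[-2n]$.
\end{prop}

For $w\in K_0(X)$ with $\chi(F_x\otimes w)\ne0$ define a numerical divisor class
on $M$ by
$$\delta(w)=c_1\big(Rp_*(\cF\otimes^L w)\big)/\chi(F_x\otimes w).$$

\begin{prop}\label{ample}
Let $k\gg0$, and let $G$ be a semi-homogeneous bundle of slope $\nu e$, with
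$\nu\ge k$, on a smooth fibre of $\pi'$. Then $\delta(G)-\delta(f^k)$ is ample.
\end{prop}

\subsection{Proof of Proposition \ref{codim}}

The first lemma is the argument of [BKR].

\begin{lem}\label{inter}
If the support of $Q_y$ has dimension at most $1$, then $Y$ is smooth at $y$ and
$Q_y\cong\cO_y[-2n]$.
\end{lem}

\begin{proof}
We use the intersection theorem in the form [BKR, 5.2, 5.3]. If a perfect complex
$Q$ on a variety of dimension $d$ has amplitude in an interval of length $l$, then
each component of its support has codimension at most $l$. If $Q$ is supported at
$y$, has amplitude in $[0,d]$, and $H^d(Q)=\cO_y$, then $y$ is a smooth point and
$Q\cong\cO_y[-d]$.

The fibre of $Q_y$ at $y'$ is $R\Hom(F_y,F_{y'})$. It lies in degrees $[0,2n]$.
For $y'\ne y$ it lies in degrees $[1,2n-1]$, by stability and Serre duality. So a
component of the support other than $\{y\}$ would have dimension at least $2$.
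Thus $Q_y$ is supported at $y$. The module $H^{2n}(Q_y)$ is cyclic. If it is not
$\cO_y$, there is a nonzero tangent vector $v$ whose first order deformation $F_v$
has $\dim\Ext^{2n}(F_y,F_v)=2$. Dually $\dim\Hom(F_v,F_y)=2$, so $F_v$ is the
trivial deformation. This contradicts the universal property of $M$.
\end{proof}

\begin{lem}\label{genvan}
Let $(g_s)_{s\in\C^d}$ be a holomorphic action on a projective scheme $Z$, such
that no line in $\C^d$ has a fixed point. Let $L$ be ample,
$N_s=g_s^*L\otimes L^{-1}$, and let $\cE$ be a coherent sheaf with
$g_s^*\cE\cong\cE$ for all $s$. Then for any integer $a\ne0$ we have
$H^*(Z,\cE\otimes N_s^a)=0$ for all but countably many $s$.
\end{lem}

\begin{proof}
Let $H\subset\Aut^0(Z)$ be the Zariski closure of the $g_s$. It is connected and
commutative. The stabilizer of the isomorphism class of $\cE$ is a constructible
subgroup, so it is all of $H$. Filter $\cE$ by the powers of the ideal of its
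reduced support, and compare each quotient with its pullback to the normalization.
These operations preserve invariance. By induction on the dimension of the support
we may thus assume that $Z$ is a normal variety on which $H$ acts faithfully.

The homomorphism $\phi:H\to\Pic^0Z$, $g\mapsto g^*L\otimes L^{-1}$, has affine
kernel, and its image is an abelian variety $T$. By Borel's fixed point theorem
the kernel of $s\mapsto N_s$ contains no line. So it is countable. The Poincar\'e
bundle gives a morphism $u:Z\to T^\vee$, equivariant for an action of $H$ by
translations. This action is transitive. Indeed, let $O\subset Z$ be a closed
orbit. It is an abelian variety, $L|_O$ is ample, and stabilizers are affine. So
$T\to\Pic^0O$ has finite kernel and $O\to T^\vee$ is onto.

The sheaves $R^iu_*\cE$ are therefore translation invariant. Hence they are
iterated extensions of line bundles in $\Pic^0T^\vee=T$ [Muk1]. Their twists by
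all but finitely many elements of $T$ have no cohomology.
\end{proof}

\begin{proof}[Proof of Proposition \ref{codim}]
There is an open set $B^\circ\subset B^1\subset B_{\rm reg}$, with complement of
codimension at least $2$, such that for $b\in B^1$ we have $\dim Y_b=n$ and there
are $n-1$ functions near $b$ whose differentials on $X$ are independent at every
point of $X_b$. For the second condition, choose a rational map
$B\dashrightarrow\C^{n-1}$ which is generically finite on a given component of the
discriminant, and apply generic smoothness to its composite with $\pi$.

The Hamiltonian flows of these functions give a fibre preserving action $g_s$ of
$\C^{n-1}$ near $X_b$, in which no line has a fixed point. Put
$N_s=g_s^*f\otimes f^{-1}$. By semi-homogeneity there are positive integers $a,c$
with $a/c=\mu$ such that
\begin{equation}\label{semihom}
g_{cs}^*F_y\cong F_y\otimes N_s^a
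\end{equation}
for $y$ over the nearby points of $B^\circ$. By semicontinuity there is a nonzero
map between the two sides for $y\in Y_b$ as well. Both are stable with the same
Hilbert polynomial, so (\ref{semihom}) holds on $Y_b$.

For $y,y'\in Y_b$ the $\cO_{X_b}$-modules $\sExt^j_X(F_y,F_{y'})$ are therefore
invariant under the flow. By (\ref{semihom}) and Lemma \ref{genvan} we get
$\Ext^*(F_y,g_s^*F_{y'})=0$ for all but countably many $s$. So the action map
$\C^{n-1}\times\operatorname{Supp}Q_y\to Y_b$ has countable fibres, and
$\dim\operatorname{Supp}Q_y\le1$. By Lemma \ref{inter}, $Y$ is smooth at $y$ and
$Q_y\cong\cO_y[-2n]$. It follows that $\dim\Ext^1(F_y,F_y)=2n$. Hence $M=Y$ near
$y$.

The birational map $X\dashrightarrow Y$ is now an isomorphism over $B^\circ$. Over
$B^1$ it is defined at the generic point of each divisor. It contracts no divisor,
because $\sigma^n$ is regular on the smooth variety $Y|_{B^1}$ and has no zeros on
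$X$. Since $\pi$ is equidimensional, the proposition follows.
\end{proof}

\subsection{Proof of Proposition \ref{ample}}

Put $\epsilon=\varpi^*\cO_B(1)$, so that $\delta(w\otimes e)=\delta(w)+\epsilon$.
Let $A'$ be a general fibre of $\pi'$, and put
$D_k=\delta(\cO_{A'})-\delta(f^k)$. On $A'$ we have $\ch G=\rk G\cdot\exp(\nu e)$.
So the class in question is $D_k+\nu\epsilon$. The map $A'\to B$ is finite. Choose
$c$ such that $\pi_*\cO_{A'}(c)$ is globally generated for all general $A'$.

\begin{claim}
$D_k+c\epsilon$ is nef for all $k\gg0$.
\end{claim}

\begin{proof}
Pull $\cF$ back along a map from a smooth projective curve $C$. Let $\cV_j$ be the
Harder--Narasimhan filtration of $\cV=p_*(\cF\otimes f^k)$, with slopes
$\mu_1>\mu_2>\cdots$. Let $\cF_j\subset\cF$ be the subsheaf generated by $\cV_j$;
the last one is $\cF$. For general $A'$ the sheaves
$\cW_j=p_*(\cF_j|_{C\times A'})$ filter $\cW=Rp_*(\cF\otimes^L\cO_{A'})$. Their
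ranks are proportional to the multiplicities of the general fibres of the $\cF_j$.
Le Potier's criterion [HL, 4.4.1] gives
$$\rk\cW_j/\rk\cW\ \ge\ \rk\cV_j/\rk\cV$$
for all $k$ beyond a bound independent of $C$. As $f$ is trivial on $A'$, the
sheaf $\cW_j/\cW_{j-1}$ is a quotient of
$(\cV_j/\cV_{j-1})\otimes\varpi^*\pi_*\cO_{A'}$. So its degree is at least its
rank times $\mu_j-c\,\epsilon\cdot C$. Summation by parts shows that the slope of
$\cW$ is at least the slope of $\cV$ minus $c\,\epsilon\cdot C$.
\end{proof}

For $l\gg k\gg0$ the class $\delta(\theta^l)-\delta(\theta^k)$ is ample. It is the
polarization given by the GIT construction of $M$ [HL, \S4.3, \S8.1]. Hence
$$D_k+(l-k+c)\epsilon=\big(\delta(\theta^l)-\delta(\theta^k)\big)+(D_l+c\epsilon)$$
is ample. Since $D_k+c\epsilon$ and $\epsilon$ are nef, $D_k+\nu\epsilon$ is ample
for every $\nu>c$. This proves Proposition \ref{ample}.

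\section{An Extension Theorem}

Put $R=\C[[t]]$, $R_m=R/t^{m+1}$ and $K=\C((t))$. A deformation of $U$ need not
extend across a subset of codimension two. We show that it does if it sits in a
projective family. We only use that $\omega_X$ is trivial and that big line
bundles on $X$ are ample.

\begin{thm}\label{extend}
Let $\cY$ be an integral projective flat $R$-scheme whose special fibre contains
$U$ as an open subscheme. Then there are a smooth projective $R$-scheme $\cX$ with
special fibre $X$ and a rational map $g:\cX\dashrightarrow\cY$ over $R$, which is
defined along $U$ and restricts to the inclusion of $U$.
\end{thm}

Let $\lambda$ be very ample on $\cY$. Its restriction to $U$ extends to a big,
hence ample, bundle $\lambda$ on $X$. We may assume that this is very ample too.
Let $U_m\subset\cY\otimes R_m$ be the open subscheme supported on $U$. The theorem
follows from the next result.

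\begin{prop}\label{sections}
The map $H^0(U_m,\lambda^j)\to H^0(U,\lambda^j)=H^0(X,\lambda^j)$ is onto for all
$m,j\ge0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{extend}]
By the proposition, $\bigoplus_j\varprojlim_mH^0(U_m,\lambda^j)$ is a graded
$R$-algebra, finite and free in each degree, whose reduction is the section ring
of $(X,\lambda)$. So it is finitely generated. Its $\Proj$ is $\cX$. The natural
homomorphism into it from the coordinate ring of $\cY$ gives $g$.
\end{proof}

It remains to prove Proposition \ref{sections}. We use Siu's induction for the
invariance of plurigenera [Siu]. Fix $m$. By Artin approximation on the Hilbert
scheme we may replace $\cY$, without changing $U_m$, by an integral projective
scheme over a smooth affine pointed curve $(T,0)$. Let $\cU\subset\cY$ be an open
set, smooth over $T$, with fibre $U$ over $0$.

Let $\Gamma\to\cY$ be a resolution on which the strict transform $X'$ of $U$ is
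smooth and has a morphism $\tau$ to $X$. The $\cO(T)$-module $H^1(\Gamma,K_\Gamma)$
is torsion free [Kol]. So $H^0(K_\Gamma+X')\to H^0(K_{X'})$ is onto. After
shrinking $\cU$ around $U$ we may therefore assume that $\omega_\cU(U)$ is
trivial. Let $S_j\subset H^0(X,\lambda^j)$ be the image of $H^0(\cU,\lambda^j)$.
These spaces form a graded ring $S$. We have to show that $S$ is the whole section
ring. We write $\cJ$ for multiplier ideals.

\begin{claim}\label{mult}
Let $\Sigma\subset S_j$ be a linear system with base ideal $\mathfrak b$ which
defines a generically finite map. Then
$H^0(X,\lambda^i\otimes\cJ(\mathfrak b^{i/j}))\subset S_i$ for all $i\ge1$.
\end{claim}

\begin{proof}
Lift $\Sigma$ to $\cU$, and let $L$ be the pullback of $\lambda$ from $\cY$ to
$\Gamma$. Choose $\Gamma$ so that $jL=H+N$, where $H$ is the free moving part of
the lifted system and $N+X'$ has simple normal crossing support. The divisor $N$
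does not contain $X'$ and is effective over $\cU$. The divisor $H$ is nef and big
over $T$. Put $c=i/j$. Kawamata--Viehweg vanishing gives
$H^1(K_\Gamma+iL-\lfloor cN\rfloor)=0$. Write $\mathfrak b\cO_{X'}=\cO(-Z)$. Then
all sections of
$$K_{X'}+(iL-\lfloor cN\rfloor)|_{X'}=K_{X'}+i\tau^*\lambda-\lfloor cZ\rfloor$$
extend to $K_\Gamma+X'+iL-\lfloor cN\rfloor$. The extensions give sections of
$\omega_\cU(U)\otimes\lambda^i\cong\lambda^i$ on $\cU$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sections}]
The linear forms on $\cY$ give a system $\Sigma_1\subset S_1$ which is free on
$U$. Resolve it by a smooth blow-up $\tau:X'\to X$ which is an isomorphism over
$U$. The moving part is $H=\tau^*\lambda-Z$, with $Z$ exceptional. The effective
divisor $K'=K_{X'/X}$ contains all exceptional divisors, so $dK'\ge Z$ for some
$d$. Since $H$ is big, there is a divisor $A\le aH$, for some $a$, such that
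$A+rK'$ is very ample for $0\le r\le d$. We regard sections of all these divisors
as sections of powers of $\lambda$ on $X$. The case $i=j$ of Claim \ref{mult} says:
\begin{quote}
$(*)$ If $s$ is a section of a power of $\lambda$, if $\Sigma\subset H^0(X',N)$ is
free with $N$ big, and if $s\Sigma\subset S$, then $sH^0(X',N+K')\subset S$.
\end{quote}
Applied to $\Sigma_1^a$ this gives $H^0(A)\subset H^0(aH+K')\subset S$. Let
$u\in H^0(X,\lambda)$ and suppose that $u^lH^0(A)\subset S$. Using $(*)$ $d$ times
we get $u^lH^0(A+dK')\subset S$. Multiply by $\Sigma_1$ and use $(*)$ once more:
$$u^{l+1}H^0(A)\subset u^lH^0\big(A+H+(d+1)K'\big)\subset S.$$
So $S_{a+l}$ contains $u^lH^0(A)$ for all $u$ and $l$. As $u$ varies these spaces
span a system whose base ideal $\mathfrak b$ does not depend on $l$. For fixed $i$
and large $l$ we have $\cJ(\mathfrak b^{i/(a+l)})=\cO_X$. Claim \ref{mult} now
gives $S_i=H^0(X,\lambda^i)$.
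\end{proof}

\section{Proof of Theorem \ref{fourier}}\label{sec-quant}

\subsection{Quantizations}

A {\em quantization} of $X$ is a flat, $t$-adically complete sheaf of $R$-algebras
$\cA$ with $\cA/t=\cO_X$, whose commutator induces the Poisson bracket of
$\sigma$. A {\em lift} of a sheaf $F$ is an $R$-flat coherent $\cA$-module with
reduction $F$. Let $\cC$ be the category of perfect complexes of $\cA$-modules,
with $t$ inverted on morphisms. We recall the following results.

\begin{thm}\label{quoted}
(i) {\rm [BK, Thm.~1.8]} A quantization has a period
$\sigma+t\omega_1+t^2\omega_2+\cdots\in H^2(X,\C)[[t]]$. The $\omega_j$ can be
prescribed arbitrarily modulo $H^{0,2}(X)$.\\
(ii) {\rm [BC], [BGKP]} A vector bundle on a Lagrangian abelian variety
$A\subset X$ lifts if and only if it is projectively flat, $\omega_j|_A=0$ for
$j\ge2$, and its slope is $\omega_1|_A$ (we fix the sign convention for $\omega_1$
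accordingly).\\
(iii) {\rm [KS, 6.2.4, 6.2.5]} The shift $[2n]$ is a Serre functor of $\cC$ over
$K$.\\
(iv) {\rm (Gabber, see [KS, \S2.3])} A coherent $\cA$-module whose support has
dimension less than $n$ is killed by a power of $t$.
\end{thm}

The setting of [KS] is analytic. It applies here because $\cA$ is locally given by
bidifferential operators [BK] and GAGA holds modulo each power of $t$. Statements
(iii) and (iv) persist over a finite extension $R'$ of $R$, as one sees by
restriction of scalars.

For an $R_m$-scheme $S$ we have the sheaf of algebras $\cA_S=\cO_S\otimes_R\cA$ on
$S\times X$. For $S$ projective and flat over $R$ we let $\cA_S$ be the limit of
these over the $S\otimes R_m$. A complete complex over $\cA_S$ is coherent if its
reduction is [KS, Ch.~1]. So derived tensor products, $R\sHom$ and direct images
along $X$ or $S$ preserve perfect complexes, and they commute with reduction
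modulo $t$. A perfect complex on the completion of $S$ comes from $S$, by
Grothendieck's existence theorem. We use these facts freely.

Let $F'_x$ and $\mu'$ be the analogues of $F_x$ and $\mu$ for $\pi'$. The number
$\rho=\chi(F'_{x'}\otimes^LF_x)$ is positive. Take $k$ large and sufficiently
divisible. Then $P=\chi(F_x\otimes f^k)$ is congruent to $\chi(F_x)=1$ modulo
$\rho$, and likewise for $\pi'$. Choose $\cA$ with
$$\omega_1\equiv(k+\mu)f-(k+\mu')e,\qquad\omega_j\equiv0\quad(j\ge2)
\qquad\text{modulo }H^{0,2}(X).$$
The class $\bar\sigma$ vanishes on Lagrangian fibres. So all $F_x\otimes f^k$ with
$x\in X^\circ$ lift. So do the dual bundles of the $F'_x\otimes e^k$. Applying
$\sExt^n(-,\cA)$, we see that the $F'_x\otimes e^k$ lift to right modules. The
same duality shows that the situation is symmetric under exchanging $(\pi,\cA)$
with $(\pi',\cA^{\rm op})$.

From now on we twist all sheaves in $M$ by $f^k$, without changing the notation.

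\subsection{The Moduli Space}

Fix a right module $G$ lifting some $F'_x\otimes e^k$. A {\em family} over an
$R_m$-scheme $S$ is an $S$-flat finitely presented $\cA_S$-module $\cF$ whose
reduction modulo $t$ is a family of sheaves in $M$. It has two determinants
$$\delta_1=\det Rp_*\cF,\qquad\delta_2=\det Rp_*(G\otimes^L_\cA\cF),$$
on which scalars act with weights $P$ and $\rho$. Choose $a,b$ with $aP+b\rho=1$.
We make a trivialization of $\delta_1^a\otimes\delta_2^b$ part of the data. Then
families have no automorphisms, and for $m=0$ they are classified by $M$.

\begin{prop}\label{moduli}
There is a projective $R$-scheme $\cM$ such that $\cM\otimes R_m$ classifies
families over $R_m$-schemes, for every $m$. It is smooth over $R$ along $U$.
\end{prop}

\begin{proof}
Suppose that $M_{m-1}$ classifies families over $R_{m-1}$, and let $\Spec\Omega$ be
an affine open subset. For an $\Omega/t$-module $N$, let $D(N)$ be the module of
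square-zero extensions of the $R_m$-algebra $\Omega$ by $N$, together with an
extension of the universal family. Families glue over fibre products of such
extensions, so $D$ is left exact. Extensions of the family are governed by the
groups $\Ext^i(\cF/t,\cF/t\otimes N)$, which are computed by a perfect complex. So
$D$ commutes with products.

The element $t^m$ of an extension defines a linear map $D(N)\to N$. It is
injective, by the universal property of $M_{m-1}$. Let $\mathfrak a$ be the
intersection of all ideals $\mathfrak b\ni t$ with $1\in D(\Omega/\mathfrak b)$.
The two properties of $D$ show that $D(N)=\Hom(\Omega/\mathfrak a,N)$. Let
$\tilde\Omega$ be the extension given by $1\in D(\Omega/\mathfrak a)$. A family over
an $R_m$-algebra $\Omega'$, with reduction in $\Spec\Omega$, gives the element
$\Omega\times_{\Omega'/t^m}\Omega'$ of $D(t^m\Omega')$. So it is induced by a map
$\tilde\Omega\to\Omega'$. Two such maps differ by a derivation of $\Omega$ which does
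not move the family, so they agree. Hence the $\Spec\tilde\Omega$ glue to a scheme
$M_m$ which classifies families over $R_m$.

The bundle $\lambda=\delta_2^P\otimes\delta_1^{-\rho}$ exists on every $M_m$ and is
ample by Proposition \ref{ample}. So the $M_m$ come from a projective $R$-scheme
$\cM$. Near a point of $U$, the scheme $\cM$ is a closed subscheme of a smooth
$R$-scheme with the same special fibre. If its ideal were nonzero, $t$ would be
nilpotent on $\cM$ at a general point of $U$. But there is a section through each
point of $X^\circ$, since those sheaves lift.
\end{proof}

Let $\cY\subset\cM$ be the reduced irreducible component containing $U$, and let
$\cF$ be the universal module on it. Theorem \ref{extend} gives
$g:\cX\dashrightarrow\cY$, which is \'etale along $U$. We know nothing else about
the special fibre of $\cY$. But we can determine the geometric generic fibre
$\cY_{\bar K}$, which is a variety of dimension $2n$.

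\subsection{The Generic Fibre}

We proceed by a series of claims.

\begin{claim}\label{pic}
$\cX_{\bar K}$ has Picard number one. In particular no curve on it specializes
into a fibre of $\pi$.
\end{claim}

\begin{proof}
Otherwise the formal deformation $\cX$ is induced from the locus in $\Def(X)$ on
which $e$ and $f$ stay of type $(1,1)$. Then all line bundles on $X$ extend to
$\cX$. By [Voi1] a smooth fibre $A$ of $\pi$ extends to a flat formal subscheme
$A_R$, since the kernel of restriction to $A$ is $e^\perp$. Twist $g^*\cF$ by a
line bundle from $\cX$ so that its reduction over $A$ is $d^*V_b\otimes f^k$,
where $d:A\times A\to J_b$ is the difference map. Its direct image along $A_R$ is
then a lift of $R\Gamma(V_b)\otimes f^k|_A=f^k|_A$. This bundle has slope
$kf\ne(k+\mu)f$, contradicting Theorem \ref{quoted}(ii).

Consequently the class of any curve on $\cX_{\bar K}$ is proportional to the
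$(2n-1)$-st power of a polarization of $\cX$. So $e$ is positive on its
specialization.
\end{proof}

\begin{claim}
There is an $R$-flat coherent $\cA_\cX$-module $\cK$, supported on $X\times_BX$,
which agrees with $g^*\cF$ on $U\times X$.
\end{claim}

\begin{proof}
Let $j:U\times X\to X\times X$ be the inclusion and $\cE=g^*\cF|_{U\times X}$. The
sheaf $\cE/t$ is flat over $U$. So its only associated point is the generic point
of $X^\circ\times_BX^\circ$. The closure of this point has dimension $3n$ and meets
$(X\setminus U)\times X$ in dimension at most $3n-2$. Hence $j_*(\cE/t)$ is
coherent, and it is supported on $X\times_BX$.

Let $W\subset X\times X$ be affine open. The module $\Gamma(W,j_*\cE)$ is
$t$-adically separated and has no $t$-torsion. Its reduction embeds into
$\Gamma(W,j_*(\cE/t))$. So it is finitely generated, and the associated coherent
sheaf $\cE_W$ is a subsheaf of $j_*\cE|_W$ supported on $X\times_BX$. Now resolve
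$g$ by a blow-up with centre disjoint from $U$. Pull $\cF$ back and push it
forward to $\cX$. The result is a coherent extension of $\cE$. Let $\cK$ be its
image in $j_*\cE$. Over $W$ this is the image of a map of coherent modules into
$\cE_W$.
\end{proof}

\begin{claim}\label{class}
Let $N$ be a perfect complex over $\cA\otimes R'$ supported on one fibre of $\pi$,
and let $N_0$ be its reduction. Then $\ch N_0\in\Q\cdot\ch F_x$ in $H^*(X,\Q)$.
\end{claim}

\begin{proof}
The kernel $\cK$ defines a functor $\Phi$ from perfect complexes on $\cX$ to
perfect complexes over $\cA$. Its left adjoint is
$\Psi(N)=(Rp_*R\sHom(N,\cK))^\vee$. Let $\Phi_0,\Psi_0$ be the reductions, which
are Fourier--Mukai functors on $X$. The kernel $Q$ of $\Psi\Phi$ is a perfect
complex on $\cX\times_R\cX$, whose reduction is supported on $X\times_BX$. By Claim
\ref{pic} the support of $Q_{\bar K}$ is finite over the first factor.

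By Proposition \ref{codim} we have $\Psi_0\Phi_0(\cO_x)=\Psi_0(F_x)=\cO_x$ for
$x\in X^\circ$. So over a neighbourhood of $X^\circ$ in $\cX$, the complex $Q$ is a
sheaf which is finite and flat of degree one. Its support contains the diagonal.
Thus the diagonal is the only $2n$-dimensional component of the support of
$Q_{\bar K}$, and it has multiplicity one. By specialization, $\Psi_0\Phi_0$ acts
on $H^*(X,\Q)$ as the identity plus an operator which raises degrees. So $\Psi_0$
acts surjectively on $H^*(X,\Q)$, and hence injectively.

The reduction of $\Psi(N)$ is supported on a fibre. By Claim \ref{pic} again,
$\Psi(N)_{\bar K}$ has finite support. So $\ch\Psi_0(N_0)$ is a multiple of the
class of a point, which is $\ch\Psi_0(F_x)$. Injectivity gives the claim.
\end{proof}

\begin{claim}\label{nocurve}
No curve on $\cY_{\bar K}$ specializes into a fibre of $\varpi$.
\end{claim}

\begin{proof}
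Let $C\subset\cY_{R'}$ be the closure of such a curve, with special fibre $C_0$.
Let $N$ be the direct image of $\cF$ along $C$. It is supported on one fibre. Put
$w=P[G/t]-\rho[\cO_X]$. Then $\chi(F_x\otimes w)=0$, and Claim \ref{class} gives
$$\deg\lambda|_{C_0}=\chi\big(C_0,Rp_*(\cF/t\otimes^Lw)\big)
=\chi(X,N_0\otimes^Lw)=0.$$
But $\lambda$ is ample.
\end{proof}

\begin{claim}\label{ff}
$\cY_K$ is smooth, and $\cF$ defines a fully faithful functor
$\Phi_1:D^b(\cY_K)\to\cC$ which has both adjoints.
\end{claim}

\begin{proof}
A point $y\in\cY(\bar K)$ extends to an $R'$-point and gives a module $F_y$. Put
$Q_y=Rp_*R\sHom(F_y,\cF)$. Its reduction has amplitude in $[0,2n]$ and is
supported on a fibre of $\varpi$. So $Q_y$ has the same amplitude on
$\cY_{\bar K}$, and finite support there by Claim \ref{nocurve}.

A nonzero map $F_y\to F_{y'}$ can be scaled to have nonzero reduction. It is then
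an isomorphism by stability, so $y=y'$. Suppose that a tangent vector of
$\cY_{\bar K}$ gives an extension which splits after inverting $t$. A multiple of
it by a power of $t$ is defined over some $R'$ and gives a split extension there.
So the vector is zero by Proposition \ref{moduli}. With these two remarks and
Theorem \ref{quoted}(iii), the proof of Lemma \ref{inter} applies word for word.
Thus $\cY_K$ is smooth and $Q_y\cong\cO_y[-2n]$ on $\cY_{\bar K}$.

Choose a resolution $\Gamma\to\cY$ which does not change the generic fibre. Since
$D^b(\cY_K)=D^b(\Gamma)[1/t]$, the pullback of $\cF$ defines $\Phi_1$. It has a
left adjoint $\Psi_1$ as before, and a right adjoint by Serre duality. We have
shown that $\Psi_1\Phi_1(\cO_y)\cong\cO_y$ for all closed points. The counit is
nonzero, hence an isomorphism, on this spanning class. So $\Phi_1$ is fully
faithful.
\end{proof}

\begin{claim}\label{iso}
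$\cY_{\bar K}\cong\cX_{\bar K}$.
\end{claim}

\begin{proof}
The valuation of $K(\cY)$ along $U$ has only one extension to $K(\cX)$. Indeed,
any other extension would be an exceptional divisor over the regular scheme $\cX$.
It would be ruled and would dominate $X$, which is not uniruled. Hence $g$ has
degree one. By Claim \ref{ff} the Serre functor of $\cY_K$ is $[2n]$, so its
canonical bundle is trivial. Therefore $g_{\bar K}$ is an isomorphism in
codimension one. By Claim \ref{pic} it is an isomorphism.
\end{proof}

\subsection{The Vector Bundle}

Write $Y_1=\cY_K$ and $\cF_1=\cF$. The same construction for $(\pi',\cA^{\rm op})$
gives $Y_2$ and a family $\cF_2$ of right modules. Let $\D=R\sHom(-,\cA)$.
Conjugating with the dualities on both sides, we obtain a fully faithful functor
$\Phi_2:D^b(Y_2)\to\cC$. Its right adjoint is
$\Phi_2^R(N)=Rp_*(\cF_2\otimes^L_\cA N)$. The functor $\Phi_2^R\Phi_1$ has the
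kernel
$$E=Rp_*(\cF_2\otimes^L_\cA\cF_1)\quad\text{on }Y_1\times Y_2,$$
of rank $\rho\ne0$.

The Serre functor of $\cC$ is a shift. So $\cC$ is the orthogonal direct sum of the
image of $\Phi_2$ and its complement. The category $D^b(Y_1)$ is idempotent complete
and indecomposable, so its image lies in one of the two summands. Since $E\ne0$, it
lies in the image of $\Phi_2$. By symmetry the two images are equal. Thus $E$ is
the kernel of an equivalence.

A geometric fibre of $E$ is $R\Gamma(F_2\otimes^LF_1)[1/t]$, where the $F_i$ are
flat modules whose supports meet in a finite set. So it lies in degrees $\le0$. By
Serre duality its dual is
$$R\Gamma\big(\D F_1[n]\otimes^L\D F_2[n]\big)[1/t].$$
By reduction modulo $t$, the module $\sExt^j(F_i,\cA)$ vanishes for $j<n$ and has
support of codimension at least $j$. By Theorem \ref{quoted}(iv), $\D F_i[n]$
becomes a flat module with the same support once $t$ is inverted. So the dual lies
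in degrees $\le0$ as well. Hence $E$ is a vector bundle.

Finally, embed both families $\cX$ in projective spaces. Choose a countable
algebraically closed subfield of $\C$ over which the special fibres are defined,
and an isomorphism $\bar K\cong\C$ over this subfield. By Claim \ref{iso}, $Y_i$
becomes a complex variety $X_i$ which lies in the same connected component as $X$
of a Hilbert scheme of smooth subvarieties. So $X_i$ is deformation equivalent to
$X$. This completes the proof of Theorem \ref{fourier}.

\section{Chern Classes of Fourier Bundles}

For a twisted bundle $E$ of rank $r$, the bundle $E^{\otimes r}\otimes\det E^{-1}$
is untwisted and depends only on $\P(E)$. As in [Mar2], let $\kappa(E)$ be the
$r$-th root of its Chern character which has rank $r$. We take it in the Chow ring.
On the $\mu_r$-gerbe of reductions of $\P(E)$ to $\mathrm{SL}_r$, the bundle $E$
becomes untwisted with trivial determinant, and $\ch E=\kappa(E)$.

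\subsection{Deformations}

Let $E$ be a Fourier bundle on $X\times Y$. By means of $q$, the K\"unneth component
of $\kappa(E)$ in $H^2(X)\otimes H^2(Y)$ defines a map
$\iota:H^2(X,\Q)\to H^2(Y,\Q)$. The following is a local version of Markman's
deformation theorem [Mar2]. It needs no stability.

\begin{prop}\label{deform}
We have $H^1(\sEnd E)=0$, and $\iota$ is a Hodge similitude with positive factor.
The bundle $\P(E)$ extends over the germ in $\Def(X)\times\Def(Y)$ along which
$\iota$ stays Hodge. The extension is a Fourier bundle at all nearby projective
points.
\end{prop}

\begin{proof}
Since $E$ gives an equivalence, the Kodaira--Spencer map identifies
$R^ip_{Y*}\sEnd E$ with $\bigwedge^iT_Y$. The Leray spectral sequence gives
$h^1(\sEnd E)=0$ and $h^2(\sEnd E)\le1+(b_2-2)+1$. As $h^2(\cO_{X\times Y})=2$, the
traceless part has $h^2(\sEnd_0E)\le b_2-2$.

The first order obstruction map $H^1(T_Y)\to H^2(\sEnd_0E)$ is contraction with the
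Atiyah class. Its values vanish on the fibres of $p_Y$, and the induced map to
$H^1(R^1p_{Y*}\sEnd_0E)=H^1(T_Y)$ is the identity up to sign. So it is bijective.
The same holds for $X$. The Kuranishi space of $\P(E)$ is cut out of
$\Def(X)\times\Def(Y)$ by $h^2(\sEnd_0E)$ equations, whose linear part is the
obstruction map. It is therefore the graph of an isomorphism.

Along this graph $\iota$ stays Hodge. The component of $\kappa(E)$ in
$H^2(\cO_X)\otimes H^0(\Omega_Y^2)$ is, up to a nonzero scalar, the map
$\bigwedge^2T_yY=\Ext^2(E_y,E_y)\to H^2(\cO_X)$ given by the trace. This is nonzero,
so $\iota(\sigma_X)\ne0$. By local Torelli $\iota$ maps an open subset of the
isotropic quadric of $X$ onto one of $Y$. So it is a similitude, and the factor is
positive because $q(\sigma,\bar\sigma)>0$.

Lastly, the canonical bundles are trivial, so a bundle is a Fourier bundle if and
only if its functor is fully faithful [C\u al, \S3.2]. This means that the trace map
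$Rp_*\sHom(E,E)[2n]\to\cO_\Delta$ on $Y\times Y$ is an isomorphism, which is an open
condition.
\end{proof}

\subsection{An Invariance Property}

Let $Y$ be a projective hyperk\"ahler manifold with $b_2\ge5$ such that $N=\NS(Y)$
is anisotropic of rank two. Let $\alpha,\alpha'$ be an isotropic basis of $N_\R$.
The zero-cycle $o=\td_{2n}(Y)/(n+1)$ has degree one. For a Fourier bundle $W$ on
$Y\times Y$ put
$$c(W)=p_{2*}\big(\kappa(W)\cdot p_1^*o\big)\in\CH(Y).$$

\begin{prop}\label{invariance}
Let $W_1,\dots,W_m$ be Fourier bundles on $Y\times Y$. There are a graded ring
endomorphism $\gamma$ of $\CH(Y)$ and a positive real number $u\ne1$ such that
$$\gamma(\alpha)=u\alpha,\qquad\gamma(\alpha')=u^{-1}\alpha',\qquad
\gamma(c(W_i))=c(W_i)\quad\text{for all }i.$$
\end{prop}

The endomorphism will be a limit of graphs, as in [Rie1]. The use of deformations
to compare Chow classes of rigid objects goes back to [Huy2].

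\begin{lem}\label{limit}
Let $\cZ,\cZ'$ be smooth proper families over a disc, with projective special fibres
$Z,Z'$. Let $\phi:\cZ\dashrightarrow\cZ'$ be bimeromorphic and an isomorphism over the
punctured disc. Then the limit of the graphs of $\phi$ induces a graded ring
homomorphism $\gamma:\CH(Z)\to\CH(Z')$. If $\phi$ lifts meromorphically to an
isomorphism of vector bundles $\cV,\cV'$, then $\gamma(c_j(\cV|_Z))=c_j(\cV'|_{Z'})$.
\end{lem}

\begin{proof}
A bounded coherent complex supported on the special fibre has derived restriction of
class zero in $K_0$. So two complexes joined by maps which are isomorphisms over the
punctured disc restrict to the same class. Let $\cG$ be the closure of the graph and
$T:K_0(Z)\to K_0(Z')$ the transform whose kernel is the restriction of $\cO_\cG$.
Applying our remark to the kernels of $T(a\otimes b)$ and $T(a)\otimes T(b)$ shows that
$T$ is multiplicative. In the same way
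$T[\bigwedge^j\cV|_Z]=[\bigwedge^j\cV'|_{Z'}]$. By Grothendieck--Riemann--Roch, $T$
preserves the codimension filtration and induces $\gamma$ on the graded ring. Finally
$c_j$ is the leading term of a universal linear combination of exterior powers.
\end{proof}

\begin{proof}[Proof of Proposition \ref{invariance}]
Let $\iota_i$ be the similitude of $W_i$. By Pell's equation there is an isometry $g$
of $H^2(Y,\Z)$ which is the identity on $N^\perp$ and has positive eigenvalues $\ne1$
on $\alpha,\alpha'$. The monodromy group has finite index in the orthogonal group
[Ver1]. So after taking a power, $g$ and all $g_i=\iota_i^{-1}g\iota_i$ are monodromy
operators. They fix the period of $Y$.

Let $h\in N$ be ample, and let $h_i$ be an integral multiple of $\iota_i^{-1}h$ in the
positive cone. Choose a germ of an arc of periods $\sigma_s\perp h$ through the period
of $Y$, whose very general member has Picard number one. For $k\in\Z$ let $\cY_k$ and
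$\cY_{i,k}$ be the deformations of $Y$ with periods
$$g^k\sigma_s\qquad\text{and}\qquad
\iota_i^{-1}g^k\sigma_s=g_i^k\iota_i^{-1}\sigma_s.$$
They are defined over discs which depend on $k$. By Proposition \ref{deform} the
Azumaya algebra $\sEnd W_i$ extends over their fibre product.

The class $g^kh$ is ample on the very general fibre of $\cY_k$, and so on all fibres
over a small punctured disc. Hence $\cY_k$ is bimeromorphic to a projective family. It
has a polarized generic fibre over the algebraically closed field of convergent Puiseux
series. By the Torelli theorem [Ver1], [Mar1, Thm.~1.3], very general fibres of $\cY_0$
and $\cY_k$ are isomorphic by a map inducing $g^k$. Polarized isomorphisms form a finite
scheme, so the same is true of the generic fibres. This applies equally to the
$\cY_{i,k}$. We obtain Azumaya algebras $\cB_{i,k}$, $k\in\Z$, on one polarized variety
$Z_i$, the generic fibre of the product of $\cY_{i,0}$ and $\cY_0$.

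We claim that the $\cB_{i,k}$ form a bounded family. The polynomials
$$x\longmapsto\int\ch(\sEnd W_i)\td(Y\times Y)\,p_1^*(\iota_i^{-1}x)^a\,p_2^*x^b$$
on $H^2(Y)$ are invariant under the circle actions given by all nearby Hodge structures.
These generate a Zariski dense subgroup of $\mathrm{SO}(q)$. So the polynomials are
invariant under $g$, and the Hilbert polynomial of $\cB_{i,k}$ does not depend on $k$.

To bound slopes, fix a compact neighbourhood of the origin in $\Def(Y)$. Over it choose
continuously varying K\"ahler forms on both factors and a hermitian metric on the
extension of $\sEnd W_i$. By the Chern--Weil formula there is one constant $C$ which
bounds the slopes of all subsheaves of its restrictions to the fibres of either
projection. A subsheaf of $\cB_{i,k}$ specializes to a very general fibre near $s=0$.
There its class $c_1/\rk$ has the form $x'g_i^kh_i+xg^kh$. If $\omega$ is the K\"ahler
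form on the second factor, restriction to a general slice gives
$x\int g^kh\cdot\omega^{2n-1}\le C$. The integral has a positive lower bound independent
of $k$, by the Fujiki relation and the inequality $q(g^kh,\omega)^2\ge q(h)q(\omega)$.
So $x$ is bounded above, and likewise $x'$. The claim now follows from [HL, 3.3.7].

Algebra structures on a bounded family of bundles are parametrized by a scheme of finite
type. By semicontinuity $H^1(\cB_{i,k})=0$. So each $\cB_{i,k}$ is rigid, and its
isomorphism class is open in this scheme. Hence only finitely many classes occur. We can
choose $k\ne l$ with $\cB_{i,k}\cong\cB_{i,l}$ for all $i$.

After a ramified base change we thus have maps $\phi:\cY_k\dashrightarrow\cY_l$ and
$\phi_i:\cY_{i,k}\dashrightarrow\cY_{i,l}$ as in Lemma \ref{limit}, such that
$\phi_i\times\phi$ lifts to the extensions of $\P(W_i)$. Let $\gamma$ and $\gamma_i$ be
the limits. By the lemma, $\gamma_i$ fixes $o$, and $\gamma_i\times\gamma$ is a ring
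homomorphism which fixes $\kappa(W_i)$. The cycle $\gamma_i$ has degree one over its
source, so $p_{2*}\circ(\gamma_i\times\gamma)=\gamma\circ p_{2*}$. Hence $\gamma$ fixes
$c(W_i)$. On $\CH^1(Y)=N_\Q$ it acts as $g^{l-k}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

By [Bea2, Cor.~2.3], the weak splitting property of $X$ is equivalent to the relation
\begin{equation}\label{goal}
\alpha^{n+1}=0\ \text{ in }\CH(X)_\C\qquad
\text{for all }\alpha\in\NS(X)_\C\text{ with }q(\alpha)=0.
\end{equation}
We first treat the essential case.

\begin{prop}\label{key}
Let $Y$ be as in Proposition \ref{invariance}, and suppose that there is a Fourier
bundle $E$ on some $Z\times Y$. Then $Y$ satisfies {\rm(\ref{goal})}.
\end{prop}

\begin{proof}
For a sufficiently ample line bundle $L$ on $Z$ put
$$W_L=p_{13*}\big(p_{12}^*E^\vee\otimes p_2^*L\otimes p_{23}^*E\big),$$
where the product is $Y\times Z\times Y$. The twists along $Z$ cancel. By Serre
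vanishing $W_L$ is a twisted vector bundle. It is the kernel of a composite of three
equivalences, so it is a Fourier bundle. These $L$ are Zariski dense in $\NS(Z)_\C$. We
use the coordinates $a,b$ given by $\iota(L)=a\alpha+b\alpha'$.

Normalize $E$ to have trivial determinant. By Grothendieck--Riemann--Roch,
$$\ch W_L=p_{13*}\big(p_{12}^*\kappa(E^\vee)\cdot p_2^*(e^L\td Z)
\cdot p_{23}^*\kappa(E)\big).$$
So $\Pi(L)=p_{2*}(\ch W_L\cdot p_1^*o)$ is a {\em polynomial} in $a,b$ with values in
$\CH(Y)_\C$. Its components of codimension $0$ and $1$ can be computed in cohomology.
By the Fujiki relation, the top degree part of the rank $r=\Pi_0(L)$ is a nonzero
multiple of $q(L)^n$. That of $\Pi_1(L)$ is a nonzero multiple of
$q(L)^{n-1}\iota(L)$. Let $s$ be the coefficient of $\alpha$ in $\Pi_1(L)$. Up to
nonzero constants,
\begin{equation}\label{leading}
r=a^nb^n+\text{lower terms},\qquad s=a^nb^{n-1}+\text{lower terms}.
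\end{equation}

On the other hand $\ch W_L=\kappa(W_L)\exp(c_1(W_L)/r)$. Divisors from the first factor
are killed by $o$. Hence
$$\Pi(L)=\exp\big(\Pi_1(L)/r\big)\cdot c(W_L).$$
In particular the classes $c(W_L)$ span a finite-dimensional space. Apply Proposition
\ref{invariance} to finitely many $W_L$ whose classes span it. The resulting $\gamma$
fixes every $c(W_L)$. It is diagonalizable on the finite-dimensional space spanned by
the homogeneous components of the classes $\alpha^i\alpha'^jc(W_L)$, with eigenvalue
$u^{i-j}$ on these. The polynomial $\Pi$ takes its values in this space. Its component
of codimension $n+1$ and eigenvalue $u^{n+1}$ is
$$\frac{s^{n+1}}{(n+1)!\,r^n}\;\alpha^{n+1},$$
and this must again be a polynomial in $a,b$. By (\ref{leading}), the quotient of the
top degree parts of $s^{n+1}$ and $r^n$ is a multiple of $a^n/b$. So $r^n$ does not
divide $s^{n+1}$. Therefore $\alpha^{n+1}=0$, and by symmetry $\alpha'^{\,n+1}=0$.
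\end{proof}

\begin{claim}\label{plane}
Let $X$ be a projective hyperk\"ahler manifold with $b_2\ge5$. Let $N\subset\NS(X)$ be
a primitive anisotropic plane containing an ample class. Then $\alpha^{n+1}=0$ for
every isotropic $\alpha\in N_\C$.
\end{claim}

\begin{proof}
The deformations of $X$ which preserve $N$ form a projective family of dimension
$b_2-4\ge1$. Rational equivalence specializes, so we may replace $X$ by a very general
member. Then $\NS(X)=N$, and the real plane spanned by $\operatorname{Re}\sigma$ and
$\operatorname{Im}\sigma$ contains no nonzero rational vector. Since $b_2\ge5$, the
monodromy orbit of such a period is dense in the period domain [Ver2], [BL, Prop.~3.11].

Take $X_1,X_2$ as in Theorem \ref{fourier}. By density there is an arbitrarily small
deformation $Y$ of $X_2$ which is related to $X$ by a parallel transport Hodge isometry.
By the Torelli theorem $Y$ is birational to $X$. So $\CH(X)\cong\CH(Y)$ as graded rings,
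compatibly with $q$ [Rie1]. Let $Z$ be the deformation of $X_1$ which corresponds to $Y$
in Proposition \ref{deform}. Both $Y$ and $Z$ have a rational $(1,1)$-class of positive
square, so they are projective [Huy1]. Thus $Z\times Y$ carries a Fourier bundle, and
Proposition \ref{key} applies.
\end{proof}

We can now verify (\ref{goal}) for any projective $X$ with $b_2\ge5$. In Picard number
one there is nothing to prove. If $\NS(X)$ is an anisotropic plane, we use Claim
\ref{plane}. If it is an isotropic plane, we use the theorem of Riess [Rie2] recalled in
the introduction, whose hypothesis holds by [EM], [OAI].

Suppose that the Picard number is at least three, and fix an ample class $h$. The
classes $w\in\NS(X)\cap h^\perp$ for which $-q(h)q(w)$ is a quadratic non-residue modulo
a fixed large prime are Zariski dense in $\NS(X)_\C\cap h^\perp$. The corresponding
planes $\langle h,w\rangle$ are anisotropic. Their complex isotropic vectors are Zariski
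dense in the isotropic cone of $\NS(X)_\C$. Since $\alpha\mapsto\alpha^{n+1}$ is a
polynomial map, Claim \ref{plane} gives (\ref{goal}). This completes the proof of
Theorem \ref{main}.

\begin{thebibliography}{BGKP}
\small
\bibitem[AV1]{AV1} E. Amerik, M. Verbitsky, Rational curves on hyperk\"ahler manifolds, IMRN (2015).
\bibitem[AV2]{AV2} E. Amerik, M. Verbitsky, Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry, IMRN (2020).
\bibitem[BL]{BL} B. Bakker, C. Lehn, A global Torelli theorem for singular symplectic varieties, J. Eur. Math. Soc. 23 (2021).
\bibitem[BC]{BC} V. Baranovsky, T. Chen, Quantization of vector bundles on Lagrangian subvarieties, arXiv:1701.01542.
\bibitem[BGKP]{BGKP} V. Baranovsky, V. Ginzburg, D. Kaledin, J. Pecharich, Quantization of line bundles on Lagrangian subvarieties, arXiv:1403.3493.
\bibitem[Bea1]{Bea1} A. Beauville, Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne, Math. Ann. 273 (1986).
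\bibitem[Bea2]{Bea2} A. Beauville, On the splitting of the Bloch--Beilinson filtration, in: Algebraic cycles and motives, vol.~2, Cambridge, 2007.
\bibitem[BV]{BV} A. Beauville, C. Voisin, On the Chow ring of a K3 surface, J. Algebraic Geom. 13 (2004).
\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, Fedosov quantization in algebraic context, Mosc. Math. J. 4 (2004).
\bibitem[BKR]{BKR} T. Bridgeland, A. King, M. Reid, The McKay correspondence as an equivalence of derived categories, J. Amer. Math. Soc. 14 (2001).
\bibitem[C\u al]{Cal} A. C\u ald\u araru, Derived categories of twisted sheaves on Calabi--Yau manifolds, thesis, Cornell, 2000.
\bibitem[EM]{EM} P. Engel, M. Mauri, Hyperk\"ahler SYZ conjecture, arXiv:2610.12277.
\bibitem[FF]{FF} S. Floccari, L. Fu, The hyper-Kummer construction, arXiv:2607.07528.
\bibitem[Fu]{Fu} L. Fu, Beauville--Voisin conjecture for generalized Kummer varieties, IMRN (2015).
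\bibitem[HS]{HS} M. Hartlieb, S. Shah, Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations, arXiv:2608.13403.
\bibitem[Huy1]{Huy1} D. Huybrechts, Compact hyperk\"ahler manifolds: basic results, Invent. Math. 135 (1999); erratum, 152 (2003).
\bibitem[Huy2]{Huy2} D. Huybrechts, Chow groups of K3 surfaces and spherical objects, J. Eur. Math. Soc. 12 (2010).
\bibitem[HL]{HL} D. Huybrechts, M. Lehn, The geometry of moduli spaces of sheaves, 2nd ed., Cambridge, 2010.
\bibitem[KK]{KK} G. Kapustka, M. Kapustka, Constructions of derived equivalent hyper-K\"ahler fourfolds, arXiv:2312.14543.
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, Deformation quantization modules, Ast\'erisque 345 (2012).
\bibitem[Kol]{Kol} J. Koll\'ar, Higher direct images of dualizing sheaves I, Ann. of Math. 123 (1986).
\bibitem[Mar1]{Mar1} E. Markman, A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in: Complex and differential geometry, Springer, 2011.
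\bibitem[Mar2]{Mar2} E. Markman, Rational Hodge isometries of hyper-K\"ahler varieties of $\mathrm{K3}^{[n]}$-type are algebraic, Compos. Math. 160 (2024).
\bibitem[Mat]{Mat} D. Matsushita, On fibre space structures of a projective irreducible symplectic manifold, Topology 38 (1999), addendum 40 (2001); Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds, Math. Res. Lett. 7 (2000); On deformations of Lagrangian fibrations, in: K3 surfaces and their moduli, Birkh\"auser, 2016.
\bibitem[MN]{MN} D. Maulik, A. Negu\c t, Lehn's formula in Chow and conjectures of Beauville and Voisin, J. Inst. Math. Jussieu 21 (2022).
\bibitem[MSY]{MSY} D. Maulik, J. Shen, Q. Yin, On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles, arXiv:2601.20289.
\bibitem[Muk1]{Muk1} S. Mukai, Semi-homogeneous vector bundles on an abelian variety, J. Math. Kyoto Univ. 18 (1978).
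\bibitem[Muk2]{Muk2} S. Mukai, Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves, Nagoya Math. J. 81 (1981).
\bibitem[OAI]{OAI} OpenAI, The strong hyperk\"ahler SYZ conjecture, preprint, 2026, github.com/openai/math.
\bibitem[Ran]{Ran} Z. Ran, Hodge theory and deformations of maps, Compositio Math. 97 (1995).
\bibitem[Rie1]{Rie1} U. Riess, On the Chow ring of birational irreducible symplectic varieties, Manuscripta Math. 145 (2014).
\bibitem[Rie2]{Rie2} U. Riess, On the Beauville conjecture, arXiv:1409.3484.
\bibitem[Siu]{Siu} Y.-T. Siu, Invariance of plurigenera, Invent. Math. 134 (1998).
\bibitem[Ver1]{Ver1} M. Verbitsky, Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds, Duke Math. J. 162 (2013), and errata.
\bibitem[Ver2]{Ver2} M. Verbitsky, Ergodic complex structures on hyperk\"ahler manifolds, Acta Math. 215 (2015), and erratum.
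\bibitem[Voi1]{Voi1} C. Voisin, Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes, in: Complex projective geometry, Cambridge, 1992.
\bibitem[Voi2]{Voi2} C. Voisin, On the Chow ring of certain algebraic hyper-K\"ahler manifolds, Pure Appl. Math. Q. 4 (2008).
\bibitem[Wie]{Wie} J. Wierzba, Contractions of symplectic varieties, J. Algebraic Geom. 12 (2003).
\end{thebibliography}

\end{document}
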